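\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tx}{\tilde x}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assums}[theo]{Assumptions}
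\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Weakly stable viscous shocks]{Long-time stability of weakly stable
multidimensional viscous shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear asymptotic stability, in every dimension $d\ge2$, of planar
viscous shocks whose Lopatinski determinant has neutral roots, under the refined
spectral condition that viscosity damps the associated surface waves. The
amplitude is arbitrary, the viscosity may be partial, and the shock may be of Lax
or undercompressive type. Earlier theorems required $d\ge3$ for the first type and
$d\ge4$ for the second. Measured from the perturbed front, small localized
perturbations decay in $H^s$ like $t^{-(d-1)/4}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large-time behavior of planar viscous shocks that carry
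surface waves. We work with systems of conservation laws
\begin{equation}\label{main}
\tilde U_t+\sum_{j=1}^dF^j(\tilde U)_{x_j}
=\sum_{j,k=1}^d\big(\mathcal B^{jk}(\tilde U)\tilde U_{x_k}\big)_{x_j},
\qquad \tilde U\in\RR^n,\quad x=(x_1,\tx)\in\RR^d,\quad d\ge2,
\end{equation}
and with a nonconstant standing profile
\begin{equation}\label{profile}
\tilde U=\bar U(x_1),\qquad \lim_{x_1\to\pm\infty}\bar U(x_1)=U_\pm .
\end{equation}

The underlying inviscid shock is \emph{uniformly stable} if its Lopatinski
determinant has no root with $\Re\lambda\ge0$. It is \emph{weakly stable} if there
are such roots and all of them are imaginary. Weak stability is not a borderline
phenomenon: it holds on open sets of parameters \cite{BRSZ}, for instance in the
D'yakov--Kontorovich regime of gas dynamics. The fate of the viscous shock is then
decided by viscosity. Zumbrun and Serre \cite{ZS} found that a neutral root
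continues to a zero
\begin{equation}\label{root}
\lambda_*(\xi)=i\tau(\xi)-\beta|\xi|^2+\cdots
\end{equation}
of the Evans function, where $\xi$ is the transverse frequency, and that
$\Re\beta\ge0$ is necessary for stability; see also \cite{BSZ}.

Zumbrun \cite{Z1,Z2} proved that the strict inequality, together with spectral
stability at nonzero frequencies, is sufficient if the dimension is large enough.
For weakly stable Lax shocks his estimates lose a factor $t^\epsilon$, and the
nonlinear theorem needs $d\ge3$. For undercompressive shocks it needs $d\ge4$;
Nguyen \cite{N} lists $d\le3$ as open. Scalar fronts, which are weakly stable but
emit no waves, were treated in \cite{Go,GM,HoZ}, and relaxation shocks with scalar
equilibrium equation in \cite{KZ}. The later results for systems in
\cite{GMWZ1,N,HX} concern uniformly stable shocks. To our knowledge, the missing
dimensions have remained open for weakly stable shocks of general systems.

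We remove both restrictions on the dimension. Our structural hypotheses are of the
type used in \cite{Z2,N}, and hold for noncharacteristic gas-dynamical shocks. Near
the closure of the range of $\bar U$, we suppose that there are smooth coordinates
$\tilde W=(\tilde u,\tilde v)\in\RR^{n-r}\times\RR^r$ and a smooth invertible
matrix $\cT(\tilde W)$ such that \eqref{main}, multiplied by $\cT$, reads
\begin{equation}\label{sym}
A^0\tilde W_t+\sum_jA^j\tilde W_{x_j}
=\sum_{j,k}\big(B^{jk}\tilde W_{x_k}\big)_{x_j}
+\begin{pmatrix}0\\ g(\nabla\tilde W,\nabla\tilde W)\end{pmatrix}.
\end{equation}
Here $g$ is bilinear, and all coefficients are smooth functions of $\tilde W$. Let
$\bar W$ be the profile in these coordinates. Bars denote evaluation at $\bar W$,
and subscripts $\pm$ denote evaluation at its limits $W_\pm$.

\begin{assums}\label{struct}\ 

(A1) $A^0=\operatorname{diag}(A^0_{11},A^0_{22})$ is symmetric and positive
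definite. The matrices $A^j_{11}$ and $A^j_\pm$ are symmetric.

(A2) For $k\in\RR^d\setminus\{0\}$, no eigenvector of
$(A^0_\pm)^{-1}\sum_jk_jA^j_\pm$ has zero $v$-component.

(A3) $B^{jk}=\operatorname{diag}(0,b^{jk})$, and
$\sum_{j,l}k_jk_l\,\eta\cdot b^{jl}\eta\ge c|k|^2|\eta|^2$ for real $k,\eta$, with
$c>0$.

(H1) $\bar A^1_{11}$ is definite, uniformly in $x_1$.

(H2) $\det A^1_\pm\ne0$.

(H3) $\bar W-W_\pm$ and its derivatives decay exponentially as $x_1\to\pm\infty$.
\end{assums}

For $\zeta=(\lambda,\xi)\in\CC\times\RR^{d-1}$ with $\Re\lambda>0$, let
$D(\zeta)\ge0$ be the modulus of the Evans function, computed in orthonormal bases
(Definition \ref{evans}). A unit vector $\hat\zeta$ is a \emph{neutral direction}
if there is a sequence $\zeta_k\to0$ with $\Re\lambda_k>0$,
$\zeta_k/|\zeta_k|\to\hat\zeta$ and $D(\zeta_k)/|\zeta_k|\to0$.

\begin{assums}[Refined spectral stability]\label{spec}\ 

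($\cD$1) On each bounded subset of $\{\Re\lambda>0\}$ we have
$D(\zeta)\ge c(\Re\lambda+|\zeta|^2)$ for some $c>0$. In particular, neutral
directions have the form $(i\tau,\xi)$ with $\tau$ real.

($\cD$2) Each neutral direction $(i\tau,\xi)$ has $\xi\ne0$ and is
\emph{nonglancing}: for both signs and all $k_1\in\RR$, the form
$\langle A^1_\pm w,w\rangle$ is definite on
\begin{equation}\label{kernel}
\cN=\ker\Big(\tau A^0_\pm+k_1A^1_\pm+\sum_{j\ge2}\xi_jA^j_\pm\Big)
\end{equation}
whenever this space is nontrivial.
\end{assums}

\begin{rem}
For characteristics of constant multiplicity, ($\cD$2) says that the normal group
velocities at a neutral root do not vanish. In that setting $D/|\zeta|$ extends
continuously to $\zeta=0$ in polar coordinates, and for a transversal profile its
limit is a nonzero multiple of the modulus of the Lopatinski determinant
\cite{ZS,MeZ2,Z2}. Suppose, as in \cite{Z2}, that $D\ne0$ for $\Re\lambda\ge0$,
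$\zeta\ne0$, and that the shock is weakly stable. Suppose also that the neutral
roots are simple and nonglancing, with $\xi\ne0$ and $\Re\beta>0$. Near each root,
$D\approx|\lambda-\lambda_*(\xi)|$ with $\Re\lambda_*\le-c|\xi|^2$, and elsewhere
$D\gtrsim|\zeta|$. Hence ($\cD$1) and ($\cD$2) hold. We need no assumption on
multiplicities, nor on the glancing set away from the neutral directions.
\end{rem}

A formal computation shows why $d=2$ is delicate. By \eqref{root}, the front
displacement $\psi$ should decay like a heat kernel in $d-1$ dimensions. It may
shed waves of amplitude $|\nabla\psi|$, which fill a region of length $t$ and have
$L^2$ norm $t^{-(d-1)/4}$. For $d=2$, a quadratic flux then has $L^1$ norm
$t^{-1/2}$, and even in the Lax case the Duhamel integral is
\[
\int_0^t(1+t-t')^{-3/4}(1+t')^{-1/2}\,dt'\approx t^{-1/4}.
\]
This reproduces the linear rate exactly, so the iteration tolerates no loss. Our
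theorem shows that it can nevertheless be closed.

\begin{theo}\label{mainthm}
Let $d\ge2$ and $s\ge[d/2]+3$, and let $\bar U$ satisfy Assumptions \ref{struct}
and \ref{spec}. There are $\varepsilon_0,C>0$ with the following property. If
\[
\varepsilon:=\|U_0\|_{H^s}+\|U_0\|_{L^1}+\|U_0\|_{L^1(\tx;L^2(x_1))}
\le\varepsilon_0,
\]
then the solution $\tilde U$ of \eqref{main} with data $\bar U+U_0$ is global, and
there is a function $\psi(\tx,t)$ such that
\begin{align}
\|\tilde U(x,t)-\bar U(x_1-\psi(\tx,t))\|_{H^s(x)}
&\le C\varepsilon(1+t)^{-(d-1)/4},\label{r1}\\
\|\psi(t)\|_{H^s(\tx)}+\|\tilde U(t)-\bar U\|_{H^s(x)}
&\le C\varepsilon(1+t)^{-(d-1)/4}\log^2(2+t),\label{r2}\\
\int_t^\infty\|\nabla_{t,\tx}\psi\|^2_{L^2(\tx)}\,dt'
&\le C\varepsilon^2(1+t)^{-(d-1)/2}.\label{r3}
\end{align}
\end{theo}

The type of the shock plays no role, except that ($\cD$1) allows only a simple
translational zero and so excludes overcompressive families. Appendix \ref{appA}
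verifies all hypotheses for an explicit undercompressive shock in two dimensions.

\subsection{Discussion and open problems}

The framework is that of Kwon and Zumbrun \cite{KZ}, who built on \cite{Z2}. One
measures the perturbation from a moving front and bounds the high-frequency
resolvent by a Kawashima-type energy estimate. A nonlinear version of the same
estimate then recovers lost derivatives. We use the energy estimate at low
frequencies too, so that the Evans function is needed only to bound the solution on
a compact interval in $x_1$. The reduction compares the problem with an
artificially damped one, as Rauch \cite{R} and M\'etivier \cite{Me} do for
hyperbolic boundary problems.

Two further points are specific to weak stability. First, the resolvent has a pole
within $O(|\xi|^2)$ of the imaginary axis, and integrating its modulus along a
contour costs a logarithm. We integrate its square instead, which costs nothing,
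and return to the time domain by Plancherel's theorem and the energy estimate.

Second, for an undercompressive shock, a source in divergence form gains no decay
inside the layer, so the front must be removed from the nonlinear terms.
Subtracting $\bar U(x_1-\psi)$, as in \cite{KZ}, leaves a localized product of
$\psi$ with the perturbation. Flattening the front everywhere, as in
\cite{GMWZ2}, leaves a product of $\psi_t$ with the perturbation that is not
controlled in $L^1(x_1)$. For $d=2$, each choice leads to a divergent time
integral in our estimates. We flatten the front only in the expanding slab
$|x_1|\lesssim1+t$, which avoids both.

Like the theorems of \cite{Z2}, ours is conditional on spectral hypotheses. Our
class of data contains $W^{1,1}\cap H^s$, but is slightly smaller than
$L^1\cap H^s$. The power of $t$ in \eqref{r2} is optimal already for scalar
equations \cite{GM,HoZ}, but we do not know whether the logarithm can be removed.
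We do not treat improved $L^p$ rates, glancing neutral roots, overcompressive
shocks, or the case $\Re\beta=0$.

\section{Preliminaries}

We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_I$ for the $L^2$ norm over
$x_1\in I$. For $Z=(Z^I,Z^{II})\in\CC^{n-r}\times\CC^r$, put $\Pi Z=(0,Z^{II})$.
Let $\omega=e^{-\theta\langle x_1\rangle}$, with $\theta>0$ so small that all
exponentially decaying profile quantities, conjugators and fast modes below are
$O(\omega^2)$. For coefficients, the notation $O(\omega)$ includes their
derivatives. Fix smooth functions $\chi_\pm(x_1)$ with $\chi_++\chi_-=1$ and
$\chi_\pm=1$ for $\pm x_1\ge1$.

\subsection{The linearized equations}

The linearization of \eqref{sym} about $\bar W$ is $\cP=\bar A^0\partial_t-L$, where
\begin{equation}\label{L}
LZ=\sum_{j,k}\partial_j(\bar B^{jk}\partial_kZ)-\sum_j\bar A^j\partial_jZ
+CZ+\sum_j\partial_j(C^jZ),
\end{equation}
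with $C,C^j=O(\omega)$ and $\Pi C^j=C^j$. We have $L\bar W'=0$. The Fourier
transform in $\tx$ gives operators $L_\xi$. For fixed $\xi$, norms are taken in
$x_1$, with $\nabla=(\partial_1,i\xi)$.

We use the standard local theory \cite{K,Z2}. The linear Cauchy problems are well
posed in $L^2$, with at most exponential growth. For data in $\bar W+H^s$ that are
uniformly close to the range of $\bar W$, \eqref{sym} has a unique local solution
with $\tilde W-\bar W\in C_tH^s$ and $\nabla\tilde v\in L^2_tH^s$. Its lifespan is
bounded below in terms of the $H^s$ norm. Energy identities are justified by
mollification.

\subsection{The Evans function}

By (H1) and (A3), the equation $(\lambda\bar A^0-L_\xi)Z=0$ is a first-order system
$\ZZ'=\mathbb A(x_1;\zeta)\ZZ$ for the phase vector
$\ZZ=(Z,\partial_1Z^{II})\in\CC^{n+r}$. The matrix $\mathbb A$ is polynomial in
$\zeta$ and converges exponentially to limits $\mathbb A_\pm(\zeta)$. Let
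$E_\pm(\zeta)$ be the space of values at $x_1=0$ of solutions decaying at
$\pm\infty$. For $\Re\lambda>0$, the matrices $\mathbb A_\pm$ have no imaginary
eigenvalues and $\dim E_++\dim E_-=n+r$ \cite{Z2}.

\begin{defi}\label{evans}
$D(\zeta)$ is the modulus of the determinant formed from orthonormal bases of
$E_+(\zeta)$ and $E_-(\zeta)$.
\end{defi}

We recall the conjugation lemma \cite{MeZ1}, for systems with analytic,
exponentially convergent coefficients. For $\zeta$ near $0$ there are matrices
$\mathrm{Id}+\Theta_\pm(x_1;\zeta)$ on $\pm x_1\ge0$ that carry solutions of the
limit systems to solutions of the full system. They are analytic in $\zeta$ and
uniformly invertible, and $\Theta_\pm$, $\Theta_\pm'$ decay exponentially.

The matrix $\mathbb A_\pm(0)$ has the semisimple eigenvalue $0$, with eigenvectors
$(w,0)$, $w\in\CC^n$, and no other imaginary eigenvalue. Indeed, by (A1) and (A3),
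a solution $x_1w+w_1$ or $e^{ik_1x_1}w$ with $k_1\ne0$ must have $A^1_\pm w=0$.
So for small $\zeta$ each limit system splits analytically into $r$ \emph{fast}
modes, with rates bounded away from zero, and $n$ \emph{slow} modes solving
\begin{equation}\label{slow}
Z'=H_\pm(\zeta)Z,\qquad
H_\pm=-(A^1_\pm)^{-1}\Big(\lambda A^0_\pm+i\sum_{j\ge2}\xi_jA^j_\pm\Big)
+O(|\zeta|^2).
\end{equation}
The phase vector $\Phi_0$ of $\bar W'$ is a nonzero solution at $\zeta=0$, and it
is fast at both ends. Continuing the fast modes in $\zeta$, we obtain solutions
$\Phi_\pm(x_1;\zeta)$ that decay at $\pm\infty$, are analytic in $\zeta$ near $0$,
and equal $\Phi_0$ at $\zeta=0$. Put $\varphi_\pm=\Phi_\pm(0;\zeta)$. Then
\begin{equation}\label{phi}
|\varphi_\pm|\approx1,\qquad\varphi_+-\varphi_-=O(|\zeta|).
\end{equation}

\subsection{A dissipative inequality}

Define
\[
\|Z\|_X^2=\|\nabla Z^{II}\|^2+\|\nabla Z\|^2_{H^{-1}}+\|\omega^{1/2}Z\|^2,
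\]
and let $X'$ be the dual norm. The next lemma combines the weights of \cite{Z2}
with Kawashima's compensator.

\begin{lem}\label{diss}
Let $\cL$ be an operator of the form \eqref{L} acting on finitely many copies of
$\CC^n$, where $C$ and $C^j$ may couple the copies. There are a function
$0\le\phi\in C_c^\infty(\RR)$ and an operator $\cM=\alpha(x_1)+\cK$ such that
\begin{equation}\label{dissineq}
\Re\langle(\cL-\phi\Pi)Z,\cM Z\rangle\le-c\|Z\|_X^2,\qquad Z\in H^1.
\end{equation}
Here $\alpha\approx1$, $\alpha'=O(\omega)$ and $\|\cK Z\|_{H^1}\lesssim\|Z\|_X$.
The operator $\cM$ is bounded on $X$, and $\bar A^0\cM$ is bounded, self-adjoint
and positive definite on $L^2$. The same holds for each fixed $\xi$, with uniform
constants.
\end{lem}

\begin{proof}
Write $Z=(u,v)$. Let $\varsigma$ be the sign of $\bar A^1_{11}$, and set
$\alpha=\exp(-\varsigma K\int_0^{x_1}\omega)$. A finite partition of unity in $x_1$
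and (A3) give G\aa rding's inequality
\[
\Re\sum\langle\bar b^{jk}\partial_kw,\partial_jw\rangle
\ge c\|\nabla w\|^2-C\|\omega^{1/2}w\|^2,
\]
which we apply to $w=\alpha^{1/2}v$. The antisymmetric part of $\bar A^j$ is
$O(\omega)$ and has zero upper left block. Integrating by parts so that no
derivative falls on $u$, we find that $\Re\langle\cL Z,\alpha Z\rangle$ is at most
\[
\int\alpha\big(-c|\nabla v|^2-cK\omega|u|^2
+C\omega|Z|(|Z|+|\nabla v|+K|v|)\big)+C_K\int\omega|v|^2,
\]
with $c,C$ independent of $K$. Use Young's inequality and fix $K$ large. This gives
the bound $-c(\|\nabla v\|^2+\|\omega^{1/2}Z\|^2)+C\|\omega^{1/2}v\|^2$. On each
line parallel to the $x_1$-axis,
\begin{equation}\label{hardy}
|v(x_1)|^2\lesssim\|v\|^2_{L^2(-1,1)}+\langle x_1\rangle\|v'\|^2_{L^2(\RR)}.
\end{equation}
Hence $C\|\omega^{1/2}v\|^2\le\frac c2\|\nabla v\|^2+\int\alpha\phi|v|^2$ for a
suitable $\phi$, and
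\begin{equation}\label{fried}
\Re\langle(\cL-\phi\Pi)Z,\alpha Z\rangle
\le-c\big(\|\nabla v\|^2+\|\omega^{1/2}Z\|^2\big).
\end{equation}

Let $\mathcal A_\pm(k)=(A^0_\pm)^{-1}\sum k_jA^j_\pm$. By (A1), (A2) and the
theorem of Shizuta and Kawashima \cite{SK}, there are smooth, odd, real
skew-symmetric matrices $K_\pm(k)$ on $|k|=1$ with
\[
\Re\langle K_\pm(k)\mathcal A_\pm(k)\eta,\eta\rangle\ge c|\eta|^2-C|\eta^{II}|^2.
\]
Let $M_\pm$ be the self-adjoint Fourier multiplier with symbol
$-i|k|\langle k\rangle^{-2}K_\pm(k/|k|)$, and put $Z_\pm=\chi_\pm Z$. Then
$\|M_\pm Z_\pm\|_{H^1}\lesssim\|\nabla Z_\pm\|_{H^{-1}}$, and
\[
\chi_\pm(\bar A^0)^{-1}(\cL-\phi\Pi)Z=-\mathcal A_\pm(\nabla)Z_\pm+G_\pm,\qquad
\|G_\pm\|_{H^{-1}}\lesssim\|\nabla v\|+\|\omega Z\|.
\]
By Plancherel's theorem, the real part of the pairing of this expression with
$M_\pm Z_\pm$ is at most
$-c\|\nabla Z_\pm\|^2_{H^{-1}}+C(\|\nabla v\|^2+\|\omega Z\|^2)$. Set
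\[
\cK=\epsilon(\bar A^0)^{-1}\sum_\pm\chi_\pm M_\pm\chi_\pm
\]
with $\epsilon$ small, and add \eqref{fried}. This proves \eqref{dissineq}, and the
other properties are immediate. Every step commutes with translations in $\tx$, so
the proof applies to each $\xi$.
\end{proof}

Fix $\phi$ for $\cL=L$, and a compact interval $I$ containing $[-1,1]$ and the
support of $\phi$. Put
\[
\kappa(\xi)=\theta_0\min(|\xi|^2,1),\qquad
\Omega=\{\zeta:\ \xi\ne0,\ \Re\lambda\ge-\kappa(\xi)\},
\]
where $\theta_0>0$ will be decreased finitely many times. Since
$\min(|\xi|,1)\|Z\|\lesssim\|Z\|_X$,
\begin{equation}\label{kappa}
\kappa\|Z\|^2\lesssim\theta_0\|Z\|_X^2,\qquad
\kappa\|Z\|_{X'}\lesssim\theta_0\|Z\|_X .
\end{equation}
For functions of time, write
$\tn Z_\gamma=\sup_te^{\gamma t}\|Z\|+(\int e^{2\gamma t}\|Z\|_X^2dt)^{1/2}$.
Solutions of forced problems vanish for $t<0$. A forcing $F$ is a compactly
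supported $L^1$ function of $t\ge0$, possibly plus a Dirac mass at $t=0$ that
carries the initial data.

\begin{cor}\label{damped}
For $\zeta\in\Omega$, the operator
$\cR(\lambda)=(\lambda\bar A^0-L_\xi+\phi\Pi)^{-1}:X'\to H^1$ exists and is
analytic in $\lambda$. Moreover,
\begin{gather}
\|\cR(\lambda)F\|_X\lesssim\|F\|_{X'},\qquad
\|Z\|_X\lesssim\|Z^{II}\|_I+\|(\lambda\bar A^0-L_\xi)Z\|_{X'},\label{res0}\\
\int_{\Re\lambda=\gamma}\|\cR(\lambda)f\|_I^2\,|d\lambda|\lesssim\|f\|^2
\qquad(\gamma>-\kappa).\label{smooth}
\end{gather}
If $(\cP+\phi\Pi)Z=F+G$ and $0\le\gamma\le\kappa$, then
\begin{equation}\label{time0}
\tn Z_\gamma\lesssim\int e^{\gamma t}\|F\|\,dt
+\Big(\int e^{2\gamma t}\|G\|_{X'}^2\,dt\Big)^{1/2}.
\end{equation}
\end{cor}

\begin{proof}
Pair the equations with $\cM Z$, and use \eqref{dissineq} and \eqref{kappa}. This
gives \eqref{time0} and the first bound in \eqref{res0} as a priori estimates. The
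first block row of the resolvent equation then bounds $\partial_1Z^I$.
Invertibility follows by continuity from large real $\lambda$. For the second bound
in \eqref{res0}, add $\phi\Pi Z$ to both sides. Finally, \eqref{smooth} is
\eqref{time0} for an initial-value problem, together with Plancherel's theorem.
\end{proof}

\section{Low-frequency estimates}

\subsection{Normal modes near the neutral directions}

\begin{lem}\label{window}
There are $0<\rho_0\le1$ and finitely many sets
\[
\cW_l=\Big\{\zeta:\ 0<|\xi|<\rho_0,\quad
\Big|\frac\lambda{|\xi|}-i\tau_l\Big|+\Big|\frac\xi{|\xi|}-\xi^l\Big|<2\eta_l\Big\}
\]
with the following properties, for all small $\theta_0$. Let $\cW=\bigcup\cW_l$,
and let $\cW'$ be the same union with $\eta_l$ in place of $2\eta_l$.

\textup{(i)} $D\gtrsim|\zeta|$ on bounded subsets of
$\{\Re\lambda>0\}\setminus\cW'$.

\textup{(ii)} On $\cW_l\cap\Omega$, the spaces $E_\pm$ have complementary
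dimensions and $D\approx|\lambda-\lambda_l(\xi)|$, where
$\Re\lambda_l(\xi)\le-c|\xi|^2\le-2\kappa(\xi)$.

\textup{(iii)} Fix $x_0\ge0$. For $\zeta\in\cW\cap\Omega$, the phase vector of any
$L^2$ solution of $(\bar\lambda\bar A^0-L_\xi^*)Z=0$ on $\pm x_1\ge x_0$ satisfies
\[
|\ZZ(x_1)|\lesssim|\ZZ(\pm x_0)|,\qquad
|\ZZ'(x_1)|\lesssim(|\xi|+\omega)|\ZZ(\pm x_0)|.
\]
\end{lem}

\begin{proof}
Fix a neutral direction, and use the coordinates $\rho=|\xi|$, $\hat\xi=\xi/\rho$,
$\hat\lambda=\lambda/\rho$ near it. We drop the subscript $\pm$ on matrices. The
matrix $H/\rho$ of \eqref{slow} is smooth up to $\rho=0$ and analytic in
$\hat\lambda$. At the base point, its imaginary eigenvalues $ik_1$ have the spaces
$\cN$ of \eqref{kernel} as eigenspaces. They are semisimple, because a Jordan chain
over $w\in\cN$ would give $\langle A^1w,w\rangle=0$ by symmetry.

The slow space therefore splits smoothly into a stable part, an unstable part, and
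perturbations of the spaces $\cN$. On a block of the last kind,
$H=\rho(ik_1+o(1))$ as the neighborhood shrinks. With
$\partial=(\partial_1,i\xi)$, solutions of the limit system satisfy
\[
\frac d{dx_1}\Big[\tfrac12\langle A^1Z,Z\rangle
-\Re\sum_k\langle B^{1k}\partial_kZ,Z\rangle\Big]
=-\Re\lambda\,\langle A^0Z,Z\rangle
-\Re\sum_{j,k}\langle B^{jk}\partial_kZ,\partial_jZ\rangle .
\]
On the block, $\partial Z=i\rho(k_1,\hat\xi)Z+o(\rho)|Z|$. By (A2) and (A3), the
last sum is at least $c\rho^2|Z|^2$. By ($\cD$2), the bracket is a uniformly
definite quadratic form in $Z$. Thus, for $\zeta\in\Omega$ and small $\theta_0$,
solutions in the block decay exponentially with a uniformly bounded propagator.
They do so forward if the form is positive, and backward if it is negative. The
stable, unstable and fast parts also have this property.

By the conjugation lemma, $E_\pm$ are restrictions of spaces that are smooth in
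$(\hat\lambda,\hat\xi,\rho)$ and analytic in $\hat\lambda$ on a full neighborhood
of the base point. Decaying solutions obey the bounds in (iii), since
$H=O(\rho)$ and the other contributions to $\ZZ'$ are $O(\omega)$. The adjoint
equation has the same structure, with $(\lambda,A^j,B^{jk})$ replaced by
$(\bar\lambda,-A^j,(B^{kj})^T)$. The same argument applies to it and gives (iii).

Complete $\varphi_\pm$ to bases of $E_\pm$ with the above regularity, and replace
$\varphi_+$ by $(\varphi_+-\varphi_-)/\rho$. The resulting determinant $\Delta$ is
smooth up to $\rho=0$ and analytic in $\hat\lambda$, and $D\approx\rho|\Delta|$. By
($\cD$1) and continuity,
\[
|\Delta|\ge c(\Re\hat\lambda+\rho)\qquad\text{for }\Re\hat\lambda\ge0.
\]
Since $\Delta$ vanishes at the base point, its zero there is simple. Hence
$|\Delta|\approx|\hat\lambda-\hat\lambda_*(\hat\xi,\rho)|$ nearby, for a smooth
function $\hat\lambda_*$. The lower bound forces $\Re\hat\lambda_*<0$ for $\rho>0$.
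Evaluating it at $\hat\lambda=i\Im\hat\lambda_*$ gives
$\Re\hat\lambda_*\le-c\rho$. This proves (ii), with $\lambda_l=\rho\hat\lambda_*$.

The set of neutral directions is compact, so finitely many of the smaller
neighborhoods cover it. A sequence violating (i) would tend to $0$ by ($\cD$1). It
would then accumulate at a neutral direction and enter $\cW'$, which is impossible.
\end{proof}

On $\cW$ we have $|\zeta|\approx|\xi|$. Define
\[
m(\zeta)=1+\sum_l\mathbf 1_{\cW_l}(\zeta)\frac{|\xi|}{|\lambda-\lambda_l(\xi)|}.
\]
By (ii), on every line $\Re\lambda=\gamma>-\kappa$,
\begin{equation}\label{m}
\int_{\cW}m^2\,|d\lambda|\lesssim1,\qquad
\int_{\cW}\frac m{|\zeta|}\,|d\lambda|\lesssim\log\Big(2+\frac1{\gamma+\kappa}\Big).
\end{equation}

\subsection{Forcing inside the layer}

We separate the translational mode by means of the norm
\[
[Z]_\zeta=\inf\big\{|\zeta||a|+\|Y\|_X:\ Z=a\bar W'+Y,\ a\in\CC\big\}.
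\]

\begin{lem}\label{local}
Let $\zeta\in\Omega$ range over a bounded set, with $\Re\lambda>0$ or
$\zeta\in\cW$. If $Z\in H^1$ solves $(\lambda\bar A^0-L_\xi)Z=f$, with $f$
supported in $I$, then
\[
[Z]_\zeta\lesssim\frac{|\zeta|}{D(\zeta)}\,\|f\|.
\]
\end{lem}

\begin{proof}
Let $\ZZ_p$ be the solution of the inhomogeneous first-order system that vanishes
to the left of $I$. Then $\ZZ-\ZZ_p$ is a homogeneous solution, with value
$e_-\in E_-$ at $0$. To the right of $I$, $\ZZ$ agrees with a homogeneous solution
having value $e_+\in E_+$ at $0$. Variation of constants gives
$|e_+-e_-|+\sup_I|\ZZ_p|\lesssim\|f\|$.

If $|\zeta|$ is bounded below, Cramer's rule gives $|e_\pm|\lesssim\|f\|/D$, and we
take $a=0$. If $\zeta$ is small, write $e_\pm=a_\pm\varphi_\pm+e_\pm^\perp$ with
$e_\pm^\perp\in E_\pm$ orthogonal to $\varphi_\pm$. Then
\[
e_+-e_-=|\zeta|a_+\,\frac{\varphi_+-\varphi_-}{|\zeta|}
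+(a_+-a_-)\varphi_-+e_+^\perp-e_-^\perp .
\]
By \eqref{phi}, this is a linear system with bounded matrix, whose determinant has
modulus comparable to $D/|\zeta|$. In particular $D\lesssim|\zeta|$, and
\[
|\zeta||a_\pm|+|e_\pm^\perp|\lesssim|\zeta|\|f\|/D.
\]
Take $a=a_-$, and recall that $\Phi_--\Phi_0=O(|\zeta|)$ on $I$.

In both cases $Y=Z-a\bar W'$ satisfies
$|\zeta||a|+\|Y\|_I\lesssim|\zeta|\|f\|/D$. Since
$(\lambda\bar A^0-L_\xi)Y=f+O(\omega|\zeta||a|)$, the second bound in \eqref{res0}
completes the proof.
\end{proof}

\subsection{$L^1$ bounds}

For functions of $x_1$, put
\[
\|F\|_{\cY}=\inf\big\{\|f\|_{L^1}+\|f\|+\|g\|_{H^1}:\ F=f+g'\big\}\ \ge\ \|F\|.
\]
For $|\xi|\le1$ we have $\|g'\|_{X'}\lesssim\|g\|_{H^1}$. So \eqref{res0} gives
\begin{equation}\label{gprime}
\|\cR(\lambda)g'\|_I\lesssim\|g\|_{H^1}.
\end{equation}

\begin{lem}\label{L1}
\textup{(i)} For $\zeta\in\cW\cap\Omega$,
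\[
\|\cR f\|_I\lesssim\|f\|_{L^1},\qquad
\|\cR g'\|_I\lesssim|\xi|\|g\|_{L^1}+\|\omega^{1/2}g\|,\qquad
\|\cR F\|_I\lesssim\|F\|_{\cY}.
\]
\textup{(ii)} If $0<|\xi|\le\min(K,1)$, $K\le2$ and $\gamma>-\kappa$, then
\[
\int_{\Re\lambda=\gamma,\ |\lambda|\le K}\|\cR(\lambda)F\|_I^2\,|d\lambda|
\lesssim K\|F\|_{\cY}^2 .
\]
\end{lem}

\begin{proof}
(i) Let $h$ be supported in $I$, with $\|h\|=1$, and put $\pi=\cR^*h$. By
\eqref{res0} and duality, $\|\pi\|_I\lesssim1$. The differential equation for $\pi$
then bounds its phase vector in $H^1(I)$. Outside $I$, Lemma \ref{window}(iii)
applies. Thus $|\pi|\lesssim1$ on $\RR$, $\|\pi'\|_I\lesssim1$, and
$|\pi'|\lesssim|\xi|+\omega$ outside $I$. The first two bounds follow from
$\langle\cR f,h\rangle=\langle f,\pi\rangle$ and
$\langle\cR g',h\rangle=-\langle g,\pi'\rangle$. The third follows from the first
and \eqref{gprime}.

(ii) By \eqref{gprime}, we may take $F=f$ with $\|f\|_{L^1}+\|f\|\le1$. Let $f_0$
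be a mollification of $f$ at scale $1/K$, and let $h$ be the primitive of $f-f_0$
that vanishes at $-\infty$. Then $h$ is the convolution of $f$ with a bounded
kernel supported in $|x_1|\lesssim1/K$. Hence
\[
\|f_0\|\lesssim K^{1/2},\qquad\|h\|\lesssim K^{-1/2},\qquad
\|h\|_{L^\infty}+\|h'\|\lesssim1 .
\]
Set $Z_0=\sum_\pm\chi_\pm(A^1_\pm)^{-1}h$. From \eqref{L},
\[
(\lambda\bar A^0-L_\xi+\phi\Pi)Z_0=h'+\lambda\bar A^0Z_0
+i\sum_{j\ge2}\xi_j\bar A^jZ_0+G.
\]
Here $G$ consists of terms $O(\omega)(h,h')$ and of first derivatives of functions
in the range of $\Pi$ with bounded $L^2$ norm. So $\|G\|_{X'}\lesssim1$, and
\[
\cR f=Z_0-\cR G+\cR\Big(f_0-i\sum_{j\ge2}\xi_j\bar A^jZ_0\Big)
-\lambda\,\cR(\bar A^0Z_0).
\]
The first two terms are bounded in $L^2(I)$ for each $\lambda$. To the last two we
apply \eqref{smooth}, using $\|f_0\|+K\|Z_0\|\lesssim K^{1/2}$.
\end{proof}

\section{Damping and high frequency estimates}

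\subsection{Resolvent bounds at all frequencies}

\begin{prop}\label{resolvent}
For $\zeta\in\Omega$, the operator $\lambda\bar A^0-L_\xi:H^1\to X'$ is invertible.
If $f$ is supported in $I$, then
\begin{equation}\label{resall}
[(\lambda\bar A^0-L_\xi)^{-1}f]_\zeta\lesssim m(\zeta)\|f\|.
\end{equation}
\end{prop}

\begin{proof}
The operator is a compact perturbation of $\cR(\lambda)^{-1}$, so it suffices to
prove \eqref{resall} as an a priori bound. Let $(\lambda\bar A^0-L_\xi)Z=f$. On
$\cW$ the bound follows from Lemmas \ref{window}(ii) and \ref{local}. On bounded
subsets of $\{\Re\lambda>0\}\setminus\cW'$, Lemmas \ref{window}(i) and \ref{local}
give it with $m$ replaced by $1$.

For high frequencies we follow the idea of \cite{KZ}. Let $\Re\lambda>0$. By
\eqref{res0},
\[
\|Z\|_X\lesssim\|Z^{II}\|_I+\|f\|.
\]
If $|\xi|$ is large, the first term on the right is absorbed, because
$|\xi|\|Z^{II}\|\le\|Z\|_X$. Otherwise, let $\chi_I$ be a cutoff equal to $1$ on
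$I$. The equation gives $|\lambda|\|\chi_IZ^{II}\|_{H^{-1}}\lesssim\|Z\|_X+\|f\|$,
and therefore
\[
\|Z^{II}\|_I^2\le\|\chi_IZ^{II}\|_{H^{-1}}\|\chi_IZ^{II}\|_{H^1}
\lesssim|\lambda|^{-1}(\|Z\|_X+\|f\|)\|Z\|_X .
\]
This is absorbed if $|\lambda|$ is large. Thus \eqref{resall} holds with $m$
replaced by $1$ on all of $\{\Re\lambda>0\}\setminus\cW'$.

For a general forcing $F$, we use the identity
\begin{equation}\label{split}
(\lambda\bar A^0-L_\xi)^{-1}F=\cR F+(\lambda\bar A^0-L_\xi)^{-1}\phi\Pi\cR F.
\end{equation}
On the set just described, it gives
$[(\lambda\bar A^0-L_\xi)^{-1}F]_\zeta\lesssim\|F\|_{X'}$, with a constant
independent of $\theta_0$.

It remains to treat $-\kappa\le\Re\lambda\le0$ with $\zeta\notin\cW$. For small
$\theta_0$, the point $\zeta'=(\lambda+2\kappa,\xi)$ lies in
$\{\Re\lambda>0\}\setminus\cW'$, and $|\zeta'|\approx|\zeta|$. At $\zeta'$, the
function $Z$ solves the equation with forcing $f+2\kappa\bar A^0Z$. By
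\eqref{kappa} and $\kappa\le\theta_0|\zeta|$, we have
$\|\kappa\bar A^0Z\|_{X'}\lesssim\theta_0[Z]_\zeta$. Hence
$[Z]_\zeta\lesssim\|f\|+\theta_0[Z]_\zeta$, and we fix $\theta_0$ small.
\end{proof}

\subsection{Linearized decay}

Choose $\ell\in C_c^\infty((-1,1);\RR^n)$ with $\int\ell\cdot\bar W'\,dx_1=1$. Let
$P$ be the Fourier projection onto $|\xi|\le1$. Given a solution of $\cP Z=F$,
define the front $\psi$ and the residual $V$ by
\begin{equation}\label{linfront}
\psi_t+\psi=-P\int\ell\cdot Z\,dx_1,\qquad\psi(0)=0,\qquad V=Z+\psi\bar W'.
\end{equation}
In this subsection $\xi\ne0$ is fixed, and hats denote Laplace transforms. Put
\[
\Lambda_\gamma(F)=\sup\big\{\|\cR(\lambda)\hat F(\lambda)\|_I:\
(\lambda,\xi)\in\cW,\ \Re\lambda>-\gamma\big\},
\]
with the value $0$ if the set is empty, as it is for $|\xi|>1$.

\begin{prop}\label{linear}
For $0\le\gamma\le\kappa(\xi)$, uniformly in $\xi$,
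\begin{gather}
\tn V_\gamma+\big\|e^{\gamma t}(|\psi_t|+|\xi||\psi|)\big\|_{L^2(t)}
\lesssim\int e^{\gamma t}\|F\|\,dt+\Lambda_\gamma(F),\label{lin1}\\
\Lambda_\gamma(F)\lesssim\int e^{\gamma t}\|F\|_{\cY}\,dt,\label{lin2}\\
e^{\gamma t}|\psi(t)|\lesssim\log(2+t)\int_{[0,t]}e^{\gamma t'}\|F\|_{\cY}\,dt'.
\label{lin3}
\end{gather}
\end{prop}

\begin{proof}
The transforms $\hat Z$, $\hat\psi$, $\hat V$ extend analytically to
$\Re\lambda>-\kappa$, by Proposition \ref{resolvent}. We claim that
\begin{equation}\label{key}
\|\hat V\|_I+|\zeta||\hat\psi|\lesssim m(\zeta)\|\cR(\lambda)\hat F(\lambda)\|_I .
\end{equation}
Split $\hat Z$ as in \eqref{split}. Since $|\lambda+1|\gtrsim1+|\zeta|$ for
$|\xi|\le1$, the contribution of $\cR\hat F$ obeys \eqref{key} directly. Write the
other term as $a\bar W'+Y$, with $|\zeta||a|+\|Y\|_X$ bounded by the right side of
\eqref{key}. If $|\xi|>1$, then $\hat\psi=0$ and the claim follows. If $|\xi|\le1$,
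its contributions satisfy
\[
(\lambda+1)(\hat\psi+a)=\lambda a-\int\ell\cdot Y\,dx_1,\qquad
\hat V=(\hat\psi+a)\bar W'+Y,
\]
which again gives \eqref{key}.

Now $\cR\hat F$ is the transform of the solution of $(\cP+\phi\Pi)Z^\flat=F$. By
\eqref{time0}, its $L^2$ norm on each line $\Re\lambda=\gamma'>-\gamma$, with
values in $L^2(I)$, is $O(\int e^{\gamma t}\|F\|)$. Outside $\cW$ we have $m=1$.
Inside $\cW$ we bound $\|\cR\hat F\|_I$ by $\Lambda_\gamma(F)$ and use the first
estimate in \eqref{m}. The Paley--Wiener theorem then bounds
\[
\big\|e^{\gamma t}\big(\|V\|_I+|\psi_t|+|\xi||\psi|\big)\big\|_{L^2(t)}
\]
by the right side of \eqref{lin1}. Since $L\bar W'=0$,
\[
(\cP+\phi\Pi)V=F+\phi\Pi V+O(\omega)(|\psi_t|+|\xi||\psi|),
\]
and \eqref{time0} gives \eqref{lin1}. Estimate \eqref{lin2} follows from
Lemma \ref{L1}(i).

By superposition, it suffices to prove \eqref{lin3} when $F$ is a Dirac mass at
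$t=0$, with value $F_0$, and $|\xi|\le1$. For $t\le1$ it follows from the bound on
$\psi_t$. For $t\ge1$, invert the transform on $\Re\lambda=-\kappa+1/t$:
\[
e^{\kappa t}|\psi(t)|\lesssim\int\frac m{|\zeta|}\|\cR(\lambda)F_0\|_I\,|d\lambda|.
\]
The part in $\cW$ is $O(\log(2+t))\|F_0\|_{\cY}$, by \eqref{m} and
Lemma \ref{L1}(i). The part with $|\zeta|\ge1$ outside $\cW$ is $O(\|F_0\|)$, by
\eqref{smooth} and the Cauchy--Schwarz inequality. On the line,
$|\zeta|\gtrsim1/t$, so the rest lies in $O(\log(2+t))$ shells
$K/2\le|\zeta|\le K$. By Lemma \ref{L1}(ii), each shell contributes
$O(K^{-1}K^{1/2}K^{1/2})\|F_0\|_{\cY}$.
\end{proof}

\subsection{The perturbation equations}

Let $\tilde W$ be a local solution of \eqref{sym}. Define $\psi$ by
\begin{equation}\label{front}
\psi_t=-P\int\ell(x_1)\cdot\big(\tilde W(x_1+\psi,\tx,t)-\bar W(x_1)\big)\,dx_1,
\qquad\psi(0)=0 .
\end{equation}
This is a Lipschitz ordinary differential equation in $PL^2(\RR^{d-1})$, solvable
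as long as $\tilde W$ exists. Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on
$[-1,1]$, and set
\begin{equation}\label{Psi}
\Psi=\chi\Big(\frac{x_1}{1+t}\Big)\psi(\tx,t),\qquad
W^\sharp(x,t)=\tilde W(x_1+\Psi,\tx,t),\qquad W=(u,v)=W^\sharp-\bar W .
\end{equation}
Put $J=1+\Psi_{x_1}$ and $p=(\nabla_{t,x}\Psi,\nabla_x^2\Psi)$. Our functionals are
$E=\|W\|_{H^s}^2$ and
\begin{align*}
\cD_0&=\|W\|_X^2+\|\nabla_{t,\tx}\psi\|^2+(1+t)^{-2}\|\psi\|^2,\\
\cD&=\cD_0+\|\nabla W\|^2_{H^{s-1}}+\|\nabla v\|_{H^s}^2 .
\end{align*}
For the rest of the section, assume $E^{1/2}+\|\psi\|\le\delta$ with $\delta$
small. Then $J\approx1$. With
$\fp=|\nabla_{t,\tx}\psi|+|\nabla_{\tx}^2\psi|+(1+t)^{-1}|\psi|$, we have
\begin{equation}\label{p}
|p|+(1+t)|\partial_1p|\lesssim\fp\,\mathbf 1_{\{|x_1|\le2(1+t)\}},\qquad
\|\fp\|_{L^2(\tx)}+\|\fp\|_{L^\infty}\lesssim\min(\delta,\cD^{1/2}).
\end{equation}
Since $\psi=P\psi$, all spatial derivatives of $p$ obey the second bound too,
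uniformly in $x_1$.

\begin{lem}\label{pert}
The function $Z=W-\Psi\bar W'$ solves $\cP Z=N$, and \eqref{linfront} holds with
$V=W-(\Psi-\psi)\bar W'$. The source $N$ has the following two descriptions.

\textup{(i)} It is a finite sum of smooth functions of $(\bar W,W,p)$ multiplied by
terms of the types
\[
O(\omega)(W,p)(W,p),\qquad O(\omega)\,p\nabla W,\qquad W\nabla W,\qquad
p\,\partial_1W,
\]
and, in the second block row only, of the types $W\nabla^2v$, $\nabla W\nabla W$
and $p\,\partial_1\nabla v$.

\textup{(ii)} $N=\bar\cT\big(\partial_tN^0+\sum_{j\ge1}\partial_jN^j\big)$, where
\[
|N^0|\lesssim|W|^2+\Psi_{x_1}^2,\qquad|N^j|\lesssim|W|^2+|\nabla W|^2+|p|^2 .
\]
\end{lem}

\begin{proof}
On the support of $\ell$ we have $\Psi=\psi$, so \eqref{front} is
\eqref{linfront}. The change of variables replaces $\partial_t$ by
$\partial_t-(\Psi_t/J)\partial_1$, and $\partial_j$ by
$\partial_j-(\Psi_{x_j}/J)\partial_1$. Thus \eqref{sym} becomes
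\begin{equation}\label{quasi}
W^\sharp_t=\sum_ja^j\partial_jW^\sharp
+\begin{pmatrix}0\\ \sum\beta^{jk}\partial_j\partial_kv^\sharp
+q(\nabla W^\sharp,\nabla W^\sharp)\end{pmatrix}.
\end{equation}
The coefficients are smooth in $(W^\sharp,p)$, and $a^j,\beta^{jk}$ do not depend
on $p$ unless an index equals $1$. By (A1), each $A^0_{11}(W^\sharp)a^j_{11}$ is
symmetric. To first order, $\tilde W-\bar W$ equals $W-\Psi\bar W'$. So the linear
part of \eqref{quasi} is $(\bar A^0)^{-1}\cP Z$, and Taylor's formula gives (i).

Let $U^\sharp$ and $\mathcal F^j$ be the conserved variable and the total fluxes of
\eqref{main}, viscous parts included, evaluated at $(x_1+\Psi,\tx,t)$. Multiplied
by $J$, equation \eqref{main} reads
\[
\partial_t(JU^\sharp)+\sum_{j\ge2}\partial_j(J\mathcal F^j)
+\partial_1\Big(\mathcal F^1-\Psi_tU^\sharp-\sum_{j\ge2}\Psi_{x_j}\mathcal F^j\Big)=0.
\]
Its linear part is $\bar\cT^{-1}\cP Z$. Expanding the quantities under the
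derivatives gives (ii).
\end{proof}

\subsection{The nonlinear damping estimate}

\begin{prop}\label{damping}
For small $\delta$, there is a functional $\cE\approx\|\nabla^sW\|^2$ with
\[
\frac{d\cE}{dt}+c(\cE+\cD)\le C\cD_0 .
\]
\end{prop}

\begin{proof}
Let $S=(\partial^\nu W)_{|\nu|=s}$. Apply $\bar A^0\partial^\nu(\bar A^0)^{-1}$ to
$\cP W=\cP(\Psi\bar W')+N$. Since $\cP\bar W'=0$, we obtain
\[
\bar A^0S_t=\cL S+G+\mathcal J,\qquad
\mathcal J=\big(\bar A^0\partial^\nu((\bar A^0)^{-1}N)\big)_{|\nu|=s}.
\]
Here $\cL$ includes the top-order commutators, and has the form required in
Lemma \ref{diss}. The term $G$ is a combination, with $O(\omega)$ coefficients, of
derivatives of $p$ and of derivatives of $W$ of order less than $s$. Take
$\cM=\alpha+\cK$ from Lemma \ref{diss} for this $\cL$, and set
\[
\cE=\langle\bar A^0S,\cM S\rangle
+\big\langle\alpha\,(A^0_{11}(W^\sharp)-\bar A^0_{11})S^I,S^I\big\rangle .
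\]
The terms $\cL S$ and $G$ contribute to $d\cE/dt$ at most
\begin{equation}\label{lincontr}
-c\|S\|_X^2+C\big(\|\nabla^sv\|^2+\|\nabla W\|^2_{H^{s-2}}+\cD_0\big).
\end{equation}
Splitting into high and low frequencies shows that $\cD\approx\|S\|_X^2+\cD_0$. It
also shows that \eqref{lincontr} is at most $-c\cD+C\cD_0$.

We claim that the remaining terms are $O(\delta\cD)$. The coefficients in
Lemma \ref{pert}(i) are bounded in $H^s+W^{s,\infty}$, and $H^{s-2}$ is an algebra.
Hence $\|\mathcal J\|_{H^{-1}}\lesssim\|N\|_{H^{s-1}}\lesssim\delta\cD^{1/2}$. This
controls the pairings of $\mathcal J$ with $\cK S$ and with $\alpha\Pi S$, whose
$H^1$ norms are $O(\cD^{1/2})$.

In the first block row of \eqref{quasi}, only the terms containing $\nabla u$ can
fail to lie in $H^s$. Write $\bar a^j=a^j(\bar W,0)$. The standard commutator
estimate gives
\begin{align*}
\mathcal J^I&=\bar A^0_{11}\sum_j(a^j_{11}-\bar a^j_{11})\partial_jS^I
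+O_{L^2}(\delta\cD^{1/2}),\\
S^I_t&=\sum_ja^j_{11}\partial_jS^I+O_{L^2}(\cD^{1/2}).
\end{align*}
Also $\|W_t\|_{L^\infty}\lesssim\delta$. So, up to $O(\delta\cD)$, the term
$2\langle\mathcal J^I,\alpha S^I\rangle$ and the derivative of the second part of
$\cE$ add up to
\[
2\sum_j\big\langle\alpha\big(A^0_{11}(W^\sharp)a^j_{11}
-\bar A^0_{11}\bar a^j_{11}\big)\partial_jS^I,S^I\big\rangle .
\]
The matrix here is symmetric, and it is $O(\delta)$ in $W^{1,\infty}$. Integration
by parts proves the claim. Since $\cE\lesssim\cD$, the proposition follows.
\end{proof}

\section{Nonlinear decay}

In this section, $N_\xi$ and $N^j_\xi$ denote Fourier transforms in $\tx$.

\begin{lem}\label{source}
If $E^{1/2}+\|\psi\|\le\delta$, then
\begin{gather}
\big\|\,\|N_\xi\|_{\cY}\big\|_{L^2(\xi)}+\sup_\xi\|N_\xi\|
\lesssim E^{1/4}\cD^{3/4}+\cD,\label{n1}\\
\sup_\xi\|N_\xi\|_{\cY}\lesssim E^{1/2}\cD^{1/2}+\cD,\label{n2}\\
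\sum_{j=0}^d\|N^j\|_{L^1}\lesssim E+(1+t)\cD,\qquad
\|N^0\|_{L^1}\lesssim E+\|\psi\|^2,\qquad
\sup_\xi\|\omega^{1/2}N^1_\xi\|\lesssim\cD.\label{n3}
\end{gather}
\end{lem}

\begin{proof}
By Minkowski's inequality and Plancherel's theorem, the $L^1(x_1)$ and $L^2(x_1)$
norms of $f_\xi$ are bounded as follows:
\begin{itemize}
\item in $L^2(\xi)$, by $\|f\|_{L^1(x_1;L^2(\tx))}$ and $\|f\|$, respectively;
\item in $L^\infty(\xi)$, by $\|f\|_{L^1}$ and $\|f\|_{L^1(\tx;L^2(x_1))}$,
respectively.
\end{itemize}
On $\RR^e$, $e\ge1$, we have
$\|w\|_{L^\infty}^2\lesssim\|w\|_{H^\mu}\|\nabla w\|_{H^\mu}$ for $\mu>e/2$. To see
this, split the Fourier integral at $|k|=\eta\le1$ and optimize in $\eta$.
Consequently $W$, $\nabla W$ and $\nabla^2v$ are $O(b)$, where
$b=E^{1/4}\cD^{1/4}$, in each of the spaces
\begin{equation}\label{mixed}
L^\infty,\qquad L^2(x_1;L^\infty(\tx)),\qquad L^2(\tx;L^\infty(x_1)).
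\end{equation}

Consider first the terms of Lemma \ref{pert}(i) other than $p\,\partial_1W$ and
$p\,\partial_1\nabla v$. They are bounded by $Cq_1q_2$, where
\[
q_1=|W|+|\nabla W|+\omega^{1/2}\fp,\qquad
q_2=|\nabla W|+|\nabla^2v|+\omega^{1/2}(|W|+\fp).
\]
We have $\|q_2\|\lesssim\cD^{1/2}$ and $\|q_1\|\lesssim E^{1/2}+\cD^{1/2}$. In the
spaces \eqref{mixed}, $q_1$ is $O(b+\cD^{1/2})$. H\"older's inequality gives
\eqref{n1} and \eqref{n2} for these terms.

The other terms have the form $hp\,\partial_1w$, where $w$ is $W$ or $\nabla v$ and
$h$ is smooth in $(\bar W,W,p)$. Their norm in $L^1(\tx;L^2(x_1))$ is at most
$C\|\fp\|\|\partial_1w\|\lesssim\cD$. For the $\cY$ norms, write them as
$f+\partial_1g$, with $g=hpw$ and $f=-\partial_1(hp)w$. By \eqref{p},
\[
|g|+|\partial_1g|\lesssim\fp(|w|+|\partial_1w|),\qquad|f|\lesssim\fp\,\varpi|w|,
\]
where $\varpi=\omega+|\nabla W|+(1+t)^{-1}\mathbf 1_{\{|x_1|\le2(1+t)\}}$. The
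function $\varpi$ is bounded in $L^\infty$ and in $L^2(x_1;L^\infty(\tx))$. Put
$\fp$ in $L^2(\tx)$. Putting $w$ and $\partial_1w$ in $L^2(x_1;L^\infty(\tx))$
gives the bound $\cD^{1/2}b$ in \eqref{n1}. Putting them in $L^2$ gives the bound
$\cD^{1/2}E^{1/2}$ in \eqref{n2}.

The first two bounds in \eqref{n3} follow from Lemma \ref{pert}(ii), because
$\|p\|^2\lesssim(1+t)\cD$ and $\|\Psi_{x_1}\|\lesssim\|\psi\|$. This is where the
cutoff in \eqref{Psi} is needed. For the last bound, put one factor
$\omega^{1/4}(|W|+|\nabla W|+\fp)$ in $L^2$ and the other in
$L^2(\tx;L^\infty(x_1))$. Both norms are $O(\cD^{1/2})$ by \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\sigma=(d-1)/4\ge1/4$. The initial perturbation $W(0)$ is $O(\varepsilon)$ in
the three norms that define $\varepsilon$. For $T$ less than the lifespan, set
\[
Q(T)^2=\sup_{0\le t\le T}(1+t)^{2\sigma}
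\Big(E(t)+\int_t^T\cD\,dt'+\frac{\|\psi(t)\|^2}{\log^4(2+t)}\Big).
\]
We claim that, as long as $Q=Q(T)$ is small,
\begin{equation}\label{claim}
Q\le C(\varepsilon+Q^2),
\end{equation}
with $C$ independent of $T$.

On a dyadic subinterval of $[0,T]$ where $1+t'\approx R$, H\"older's inequality
gives
\begin{equation}\label{dyadic}
\begin{gathered}
\int(E^{1/4}\cD^{3/4}+\cD)\,dt'\lesssim Q^2R^{1/4-2\sigma}\le Q^2R^{-\sigma},\\
\int(E^{1/2}\cD^{1/2}+\cD)\,dt'\lesssim Q^2,\qquad
\int(E+(1+t')\cD)\,dt'\lesssim Q^2R^{1/2}.
\end{gathered}
\end{equation}
Fix $t\in[0,T]$. On $[0,T]$, the function $Z$ of Lemma \ref{pert} solves
$\cP Z=F_1+F_2$, where
\[
F_1=\bar A^0W(0)\,\delta_{t'=0}+N\mathbf 1_{[0,t/2]},\qquad
F_2=N\mathbf 1_{[t/2,T]}.
\]
We estimate the contributions of $F_1$ and $F_2$ to $\|\psi(t)\|$ and to
\[
\Gamma=\|V(t)\|
+\Big(\int_t^T\big(\|V\|_X^2+\|\nabla_{t,\tx}\psi\|^2\big)dt'\Big)^{1/2}.
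\]

\emph{Recent times.} Apply Proposition \ref{linear} to $F_2$ with $\gamma=0$, and
take the $L^2$ norm in $\xi$. By \eqref{n1} and \eqref{dyadic}, the contribution to
$\Gamma$ is $O(Q^2(1+t)^{-\sigma})$. The contribution to $\|\psi(t)\|$ is at most
$\log(2+t)$ times this bound.

\emph{Early times.} Apply Proposition \ref{linear} to $F_1$ with
$\gamma=\kappa(\xi)$. On the support of $F_1$, the weight is at most
$e^{\kappa t/2}$. For $|\xi|>1$ we have $\psi=0$ and $\Lambda_\kappa=0$. By
\eqref{lin1}, \eqref{n1} and \eqref{dyadic}, these frequencies contribute
$O(e^{-\theta_0t/2}(\varepsilon+Q^2))$.

Let $|\xi|\le1$. The same bounds give
\[
\int e^{\kappa t'}\|F_{1,\xi}\|\,dt'\lesssim e^{\kappa t/2}(\varepsilon+Q^2).
\]
To estimate $\Lambda_\kappa$, we use the conservation form. By
Lemma \ref{pert}(ii), the Laplace transform of $N_\xi\mathbf 1_{[0,t/2]}$ is
\begin{multline*}
\int_0^{t/2}e^{-\lambda t'}\Big(\bar\cT\Big(\lambda N^0_\xi
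+i\sum_{j\ge2}\xi_jN^j_\xi\Big)+\partial_1(\bar\cT N^1_\xi)-\bar\cT'N^1_\xi\Big)dt'\\
+\bar\cT\big(e^{-\lambda t/2}N^0_\xi(t/2)-N^0_\xi(0)\big).
\end{multline*}
On $\cW$ we have $|\lambda|\lesssim|\xi|$. Lemma \ref{L1}(i), \eqref{n3} and
\eqref{dyadic} therefore give
\begin{align*}
e^{-\kappa t/2}\Lambda_\kappa(F_{1,\xi})
&\lesssim\varepsilon+Q^2+\int_0^{t/2}\big(|\xi|(E+(1+t')\cD)+\cD\big)dt'\\
&\lesssim\varepsilon+Q^2\big(1+|\xi|(1+t)^{1/2}\big).
\end{align*}
By \eqref{lin1}, the contribution of the mode $\xi$ to $\Gamma$ is at most
\[
Ce^{-\kappa t/2}\big(1+|\xi|(1+t)^{1/2}\big)(\varepsilon+Q^2).
\]
By \eqref{lin3}, \eqref{n2} and \eqref{dyadic}, its contribution to $\psi(t)$ is at
most $Ce^{-\kappa t/2}\log^2(2+t)(\varepsilon+Q^2)$. Finally,
\[
\int_{|\xi|\le1}e^{-\theta_0|\xi|^2t}\big(1+|\xi|^2(1+t)\big)\,d\xi
\lesssim(1+t)^{-2\sigma}.
\]

\emph{Closing the estimate.} We have shown that
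$\Gamma+\|\psi(t)\|/\log^2(2+t)\lesssim(\varepsilon+Q^2)(1+t)^{-\sigma}$ for all
$t\le T$. The difference $W-V=(\Psi-\psi)\bar W'$ is supported in $|x_1|\ge1+t$, so
it is $O(e^{-\theta t}\|\psi\|)$ in $H^1$. Hence
\[
\|W(t)\|^2+\int_t^T\cD_0\,dt'+\frac{\|\psi(t)\|^2}{\log^4(2+t)}
\lesssim(\varepsilon+Q^2)^2(1+t)^{-2\sigma}.
\]
Proposition \ref{damping} gives
\[
\cE(t)\lesssim e^{-ct}\varepsilon^2+\int_0^te^{-c(t-t')}\cD_0\,dt',\qquad
\int_t^T\cD\,dt'\lesssim\cE(t)+\int_t^T\cD_0\,dt'.
\]
Splitting the first integral at $t/2$, we find that both quantities are
$O((\varepsilon+Q^2)^2(1+t)^{-2\sigma})$. This proves \eqref{claim}.

The function $Q$ is continuous and $Q(0)\lesssim\varepsilon$. So for small
$\varepsilon$ we have $Q\lesssim\varepsilon$ throughout the lifespan. At the point
$(x_1+\Psi,\tx)$, the function $\tilde W-\bar W(\cdot-\psi)$ equals
\[
W+\bar W(x_1)-\bar W(x_1+\Psi-\psi).
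\]
The last difference is $O(e^{-\theta t}\|\psi\|)$ in $H^s$. The change of variables
is uniformly close to the identity with all its derivatives, so it preserves $H^s$
norms up to a constant. Also
\[
\|\bar W(\cdot-\psi)-\bar W\|_{H^s}\lesssim\|\psi\|_{H^s}\lesssim\|\psi\|.
\]
Thus $\tilde W-\bar W$ stays small in $H^s$, and the solution is global. Returning
to the conserved variables gives \eqref{r1}--\eqref{r3}.
\end{proof}

\appendix
\section{An undercompressive example}\label{appA}

Take $d=2$ and $b\ne0$, and add a transverse drift to the complex Burgers equation
of \cite{LZ}:
\[
w_t+(w^2-z^2)_{x_1}=\Delta w,\qquad z_t-(2wz)_{x_1}+bz_{x_2}=\Delta z .
\]
The profile $(w,z)=(-\tanh x_1,0)$ has $A^1_\pm=\operatorname{diag}(\mp2,\pm2)$.
One characteristic enters and one leaves on each side, so the shock is
undercompressive. Assumptions \ref{struct} hold with $r=n=2$.

The eigenvalue equations decouple:
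\[
\lambda_1w-2(w\tanh x_1)'=w'',\qquad\lambda_2z+2(z\tanh x_1)'=z'',
\]
where $\lambda_1=\lambda+\xi^2$ and $\lambda_2=\lambda_1+ib\xi$. With
$\mu_j=\sqrt{1+\lambda_j}$, the solutions decaying at $\pm\infty$ are
\[
w=\big(e^{\mp\mu_1x_1}\operatorname{sech}x_1\big)',\qquad
z=e^{\mp\mu_2x_1}\cosh x_1 .
\]
At $x_1=0$ these have $(w,w')=(\mp\mu_1,\lambda_1)$ and $(z,z')=(1,\mp\mu_2)$.
Therefore
\[
D(\zeta)=\frac{2|\mu_1\lambda_1|}{|\mu_1|^2+|\lambda_1|^2}\cdot
\frac{2|\mu_2|}{1+|\mu_2|^2}\approx|\lambda+\xi^2|
\]
on bounded subsets of $\{\Re\lambda>0\}$. This gives ($\cD$1), and shows that the
neutral directions are $(0,\pm1)$. At these directions the matrix in
\eqref{kernel} is $\operatorname{diag}(\mp2k_1,\ \pm2k_1+b\xi)$. Since
$b\xi\ne0$, its kernel is trivial or a coordinate axis, and ($\cD$2) holds. The
shock is thus weakly but not uniformly stable, and Theorem \ref{mainthm} applies
to it.

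\end{document}
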